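\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Vicious walks with general steps and random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $N$ walkers on the real line, each taking $T$ steps with density $e^{-V}$, where $V''$ is bounded above and below by positive constants. The walkers start from any configuration with comparable spacings and are conditioned to keep their order. Their final positions are free. It is proved that when $N$ and $T$ tend to infinity, in any manner, the standardized final position of the leading walker converges to the standardized GOE Tracy--Widom law. The first $k$ walkers converge jointly to the limit of the $k$ largest GOE eigenvalues. No exact formula and no assumption of low density is used. Monotonicity and a Mermin--Wagner argument show that the edge has Brownian scaling limits. These are identified by a decimation identity, time inversion, and the Aggarwal--Huang characterization of the Airy line ensemble.
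\end{abstract}

\section{Introduction}

Vicious walkers \cite{Fisher} are random walks on a line that are conditioned never to meet. When the steps are $\pm1$ and the final positions are free, the paths can be encoded by Young tableaux \cite{GOV}. Baik \cite{Baik} used this to prove that the leading walker has GOE Tracy--Widom fluctuations, and predicted that the $k$th walker behaves like the $k$th GOE eigenvalue. The formulas behind that proof are lost for a general step distribution. In this paper we show that the limit law survives.

Let $V\in C^2(\R)$ satisfy $\int e^{-V}=1$ and
\begin{equation}\label{V}
 0<\lambda\le V''\le\Lambda<\infty .
\end{equation}
No symmetry is assumed. Fix $0<d_0\le d_1$ and choose starting points $b_1>\dots>b_N$ with
\begin{equation}\label{b}
 d_0\le b_k-b_{k+1}\le d_1 .
\end{equation}
Let $S_1,\dots,S_N$ be independent random walks with step density $e^{-V}$ and $S_k(0)=b_k$, and condition on
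\[
 S_1(n)>S_2(n)>\dots>S_N(n),\qquad n=1,\dots,T .
\]
We study the final positions $Y_k=S_k(T)$. Write $\mu_{N,T}$ and $\sigma_{N,T}$ for the mean and the standard deviation of $Y_1$.

We recall the limit law. The ordered eigenvalues of an $n\times n$ GOE matrix have density proportional to $\prod_{i<j}(\lambda_i-\lambda_j)e^{-\sum\lambda_i^2/2}$. The variables $\sqrt2\,n^{1/6}(\lambda_k-\sqrt{2n})$ converge jointly to a sequence $\chi_1>\chi_2>\cdots$, the GOE Airy points. By \cite{TW}, $\chi_1$ has distribution function
\[
 F_1(x)=\exp\Big\{-\frac12\int_x^\infty\big(q(y)+(y-x)q(y)^2\big)dy\Big\},
\]
where $q''=xq+2q^3$ and $q\sim\mathrm{Ai}$ at $+\infty$. Let $\mu_1$ and $\sigma_1$ be the mean and the standard deviation of $\chi_1$.

Our main result is the following.

\begin{thm}\label{main}
Assume \eqref{V} and \eqref{b}. Let $N\to\infty$ and $T\to\infty$, with no relation between them. Then for every $k$,
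\[
 \Big(\frac{Y_i-\mu_{N,T}}{\sigma_{N,T}}\Big)_{i\le k}\Longrightarrow
 \Big(\frac{\chi_i-\mu_1}{\sigma_1}\Big)_{i\le k},
\]
with convergence of all moments. In particular
\[
 \Prob\big(Y_1\le\mu_{N,T}+x\,\sigma_{N,T}\big)\longrightarrow F_1(\mu_1+\sigma_1x).
\]
Moreover $\sigma_{N,T}\to\infty$ and $\sigma_{N,T}=o(\sqrt T)$.
\end{thm}

Thus the limit remembers neither the steps, nor the starting points, nor the ratio $N/T$. The theorem includes $N\asymp T$, and also $N\gg T$, which corresponds to the infinite system of \cite{Baik}. In these regimes most walkers stay at distance of order one from their neighbours, and the system as a whole is not close to Brownian motions.

Two things are not proved here. We do not determine the order of $\sigma_{N,T}$, which should be $T^{1/3}$ when $N\ge cT$. We also do not treat lattice steps.

Let us compare with earlier results. For solvable models with free ends the GOE statistics are known in great detail; see \cite{NF,KT,BBNV}, and \cite{DY,HY} for the limiting line ensembles. For general steps, Baik and Suidan \cite{BS} obtained the GUE law for bridges when $N$ grows very slowly with $T$. Denisov, FitzGerald and Wachtel \cite{DFW} obtained the Airy line ensemble for a related $h$-transformed process with $N=T^a$, $a<3/50$. Both works approximate all the walkers by Brownian motions. Aggarwal and Huang \cite{AH} proved that a Brownian line ensemble on $\R$ with a parabolic top curve is the Airy line ensemble. Their theorem has been applied to vertex models, for instance to alternating sign matrices \cite{Liao}, and it is the one deep result that we use. It cannot be applied directly, because we work at the end of the time interval and do not know the limit shape.

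The first step of the proof is to rescale by the expected gap $\E(Y_1-Y_2)$, whatever its size. A Mermin--Wagner argument, in the form due to Pfister \cite{Pf}, shows that this gap diverges. Monotonicity, used as in \cite{CH}, then gives Brownian limits in which all gaps grow sublinearly in time. The second step removes the free end. We superpose two copies and keep every other point, as Forrester and Rains \cite{FR} did for classical ensembles. With Warren's intertwining \cite{W}, this produces an ensemble on the whole line. The third step compares that ensemble with its images under time inversion, in analogy with the method of moving spheres \cite{LZ}. The comparison forces its top curve to be a parabola. Gap monotonicity and the idea of removing a distant floor come from \cite{AH}; we prove the forms that we need.

Section \ref{sec2} contains the estimates for the walkers and ends with the proof of Theorem \ref{main}. The results on Brownian motions that it uses are proved separately in Section \ref{sec3}.

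\section{Proof}\label{sec2}

We may assume that the steps have mean $0$ and variance $1$. We read time backwards, setting $x_k(t)=S_k(T-t)$, and interpolate linearly. The free end is now at $t=0$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $V,d_0,d_1$.

A \emph{system} is a finite family of such walks on an interval, with prescribed endpoints, conditioned to stay ordered and possibly to stay above a \emph{floor} and below a \emph{ceiling}. On an interval $[0,\tau]$ we also allow the end at $0$ to be free. Given the rest of the configuration, any block of consecutive walkers on any interval is a system. \emph{Brownian systems} are defined in the same way from standard Brownian motions. We use four standard facts; the first two hold for both kinds of systems.

\medskip\noindent
(F1) Since $V$ is convex, Holley's inequality shows that a system is stochastically increasing in its endpoints, floor and ceiling. Hence two systems whose data differ by at most $\eta$ can be coupled to differ by at most $\eta$. Brownian systems with touching data are defined by this continuity.

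\medskip\noindent
(F2) As a function of the steps, the density of a system is $\lambda$-uniformly log-concave on a convex set. So Lipschitz functions of the steps have Gaussian concentration. In particular the centred increments of $x_k$ are sub-Gaussian with variance at most $|t-t'|/\lambda$, and by chaining their maximum over an interval of length $\tau$ is sub-Gaussian on the scale $\sqrt\tau$. Also, every linear functional $G$ is log-concave. A tight family of log-concave variables has uniformly exponential tails. If $G\ge0$, then $\Prob(G\ge\E G)\ge1/e$, and $\E G\to\infty$ implies $G\to\infty$ in probability.

\medskip\noindent
(F3) If the diffusively rescaled data of a system with a fixed number of walks converge uniformly, the rescaled system converges to the Brownian system. For separated data this is the invariance principle, and (F1) gives the general case. After a shear, a bridge of any slope is a bridge of slope zero for tilted steps, which again satisfy \eqref{V}. So the convergence is uniform in the slope, with a diffusion coefficient at most $1/\lambda$.

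\medskip\noindent
(F4) Consider $K$ Brownian curves on $[0,\tau]$ with no floor or ceiling and all prescribed endpoints at $0$. If both ends are pinned, they are the eigenvalues of a Hermitian Brownian bridge. If one end is free, the positions there are $\sqrt\tau$ times the GOE eigenvalues \cite{KT}. In both cases $\max_{k,t}|x_k(t)|\le C\sqrt{K\tau}$, except with probability $e^{-K}$. At a free end $x_1\ge c\sqrt{K\tau}$, except with probability $Ce^{-cK}$, and also in mean if $K\ge2$.

\medskip
We start with a consequence of (F1).

\begin{lem}\label{inter}
Consider a system with no floor or ceiling whose endpoints are at least $d\ge0$ apart. Given $x_1,\dots,x_j$, the family $(x_{j+k})_k$ is stochastically dominated by the unconditioned family $(x_k-jd)_k$.
\end{lem}

\begin{proof}
Remove the ceiling $x_j$. Raise the endpoints of $x_{j+k}$ to those of $x_k-jd$. Then add the $j$ missing walkers underneath. Each operation raises the law.
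\end{proof}

Put
\begin{gather*}
 m_k(t)=\E x_k(t),\qquad w_K(t)=m_1(t)-m_K(t),\\
 h(t)=m_1(0)-m_1(t),\qquad s=w_2(0).
\end{gather*}
The function $h$ is nondecreasing: given $x_1(t')$, removing the floor on $[0,t']$ leaves a walk of mean zero. By Lemma \ref{inter}, $x_1(0)-m_1(0)\le\E[x_1(0)-x_2(0)\mid x_1]$. Hence
\begin{equation}\label{conc}
 \E|x_1(0)-m_1(0)|\le2s .
\end{equation}

\begin{lem}\label{MW}
As $T\to\infty$, we have $s\to\infty$, uniformly in $N\ge2$.
\end{lem}

\begin{proof}
Suppose that $s$ is bounded along a sequence, and let constants depend on this bound. Put $m=m_1(0)$ and $u_k(t)=t+m-x_k(t)$. By \eqref{conc}, (F2) and $h\ge0$,
\[
 \Prob(x_1(t)\ge m+y)\le Ce^{-cy/(1+\sqrt t)} .
\]
By Lemma \ref{inter}, $x_k(t)$ is dominated by $x_1(t)-(k-1)d_0$. Summing, we get for $r\ge1$
\begin{equation}\label{count}
 \E\#\{k:u_k(0)\le r\}\le Cr,\qquad \E\#\{(k,t):u_k(t)\le r\}\le Cr^2 .
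\end{equation}
Also $u_k(T)\ge T$, because $m\ge b_1$.

Fix a large $R<T$. Choose a smooth $F$ with $F=1$ on $(-\infty,\sqrt R]$, $F=0$ on $[R,\infty)$ and $|F'(u)|\le C/(u\log R)$. Let $\Psi(u)=\int_u^\infty F'^2$. Write $\nabla f=f(t)-f(t+1)$; sums below are over all $k$ and $0\le t<T$.

The vector field which moves $x_k(t)$ at speed $\Psi(u_k(t))$ is tangent to the faces $x_k(t)=x_{k+1}(t)$. Integration by parts therefore gives
\[
 \E\sum V'(\nabla x_k)\,\nabla\Psi(u_k)=\E\sum F'(u_k)^2 .
\]
Since $u_k(t+1)-u_k(t)=\nabla x_k+1$, \eqref{V} and the Cauchy--Schwarz inequality give
\[
 \big(V'(\nabla x_k)-V'(-1)\big)\nabla\Psi(u_k)\ge\lambda\,(\nabla F(u_k))^2 .
\]
The sum of $\nabla\Psi(u_k)$ over $t$ is $\Psi(u_k(0))$. So the quantity $Q=\sum(\nabla F(u_k))^2+\sum F'(u_k)^2$ satisfies, by \eqref{count},
\[
 \E Q\le C\,\E\sum F'(u_k)^2+C\,\E\sum_k\Psi(u_k(0))\le C/\log R .
\]

Fix $L$, and take $R$ so large that $L|F'|\le1/2$ and that the event
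\[
 A=\{|x_1(0)-m|\le8s,\ Q\le L^{-2}\}
\]
has probability at least $1/2$. The two maps $x_k(t)\mapsto x_k(t)\pm LF(u_k(t))$ are bijections which preserve the order and the endpoints. For each of them, form the ratio of the new density to the old, times the Jacobian. As $V''\le\Lambda$, the product of the two ratios is at least $e^{-CL^2Q}$. Hence one of the two images of $A$ has probability at least $c$, with $c$ independent of $L$. On that image $|x_1(0)-m|\ge L-8s$. For large $L$ this contradicts \eqref{conc}.
\end{proof}

Set $\eps_K(\tau)=\sqrt{K\tau}+C_K$, where $C_K$ is a large constant depending on $K$. For Brownian systems take $C_K=0$.

\begin{lem}\label{height}
Consider a system of $K$ walks on an interval of length $\tau$. Suppose that its endpoints and floor lie below a line $\ell$, which is horizontal if there is a free end. Then $\E\max(x_1-\ell)\le C\eps_K(\tau)$. If instead the endpoints and ceiling lie above $\ell$, then $\E\max(\ell-x_K)\le C\eps_K(\tau)$.
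\end{lem}

\begin{proof}
By reflection and (F1), we may take the floor to be $\ell$ and the endpoints at height $C\sqrt{K\tau}$ above it. By (F4), the Brownian system without floor avoids $\ell$ with probability at least $1/2$. Together with (F2), this proves the Brownian case. Then (F3) and (F2) give the bound for walks when $\tau\ge\tau_K$, uniformly in the slope. For $\tau<\tau_K$, space the endpoints one unit apart. Independent bridges then meet the constraints with probability bounded below in terms of $K$.
\end{proof}

The next lemma contains all that we need to know about the mean profile.

\begin{lem}\label{means}
Consider a system with no floor or ceiling, let $G=x_1-x_K$, and let $t=\theta t_1+(1-\theta)t_2$ with $0<\theta<1$ and $t_1<t_2$.
\begin{enumerate}
\item[(i)] There is a line $\ell$ with $\ell\ge m_K$ on $[t_1,t_2]$ and $\ell(t)\le m_K(t)+C\eps_K(t_2-t_1)$. With $D_i=(G(t_i)+m_K(t_i)-\ell(t_i))_+$,
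\[
 w_K(t)\le\theta\,\E D_1+(1-\theta)\,\E D_2+C\eps_K(t_2-t_1).
\]
\item[(ii)] Both $f=-m_K$ and $f=w_K$ satisfy
\[
 f(t)\le\theta f(t_1)+(1-\theta)f(t_2)+C\eps_K(\min\{t-t_1,t_2-t\}).
\]
\item[(iii)] Suppose that the system is on $[0,T]$ with a free end, or is Brownian on $[-T,T]$ with the same endpoints at both ends. Put $e_K(\tau)=\eps_K(\tau)+\tau w_K(T)/T$. Then for $0\le\tau\le T$,
\[
 |w_K(\tau)-w_K(0)|\le Ce_K(\tau),\qquad \min\{w_K(0),h(\tau)\}\le Ce_K(\tau).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Take the top $K$ walks on $[t_1,t_2]$, remove their floor, and lower their endpoints to $x_K(t_1)$ and $x_K(t_2)$. By Lemma \ref{height}, $m_K$ lies above its chord up to an error $C\eps_K(t_2-t_1)$. The same holds on subintervals. So we may take for $\ell$ a supporting line at $t$ of the least concave majorant of $m_K$.

Let $Z=x_K-m_K$ and $M=\max_{[t_1,t_2]}|Z-Z(t_1)|$. Then $\E M\le C\sqrt{t_2-t_1}$. Add to $\ell+Z(t_1)+M$ the line with values $D_i$ at $t_i$. The result lies above the floor and the endpoints of the top $K-1$ walks. Lemma \ref{height} now gives (i).

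Since $D_i\le G(t_i)$, we have proved (ii) with the error $C\eps_K(t_2-t_1)$. Let $\varphi(u)$ be the difference between $f$ and its chord at distance $u$ from an end of the interval. Then $\varphi(u)\le\frac12\varphi(2u)+C\eps_K(2u)$. Iterating until $2^ju$ exceeds half the length gives (ii).

For (iii), the same two arguments apply with horizontal lines, on $[0,\tau]$ or on $[-\tau,\tau]$. The first gives $m_K\le m_K(0)+C\eps_K(\tau)$ on that interval. The second then gives
\begin{equation}\label{drop}
 w_K(0)\le\E(G(\tau)-r)_++C\eps_K(\tau),
\end{equation}
where $r=m_K(0)-m_K(\tau)\ge-C\eps_K(\tau)$. Thus $w_K(0)\le w_K(\tau)+C\eps_K(\tau)$. The opposite bound is (ii) on $[0,T]$. Now \eqref{drop} reads $\E\min\{G(\tau),r\}\le Ce_K(\tau)$, and $r\ge h(\tau)-Ce_K(\tau)$. The last claim follows from $\Prob(G(\tau)\ge w_K(\tau))\ge1/e$.
\end{proof}

A \emph{Brownian line ensemble}, on $\R$ or on $[0,\infty)$ with a free end, is an infinite ordered sequence of random continuous curves $\cG_1\ge\cG_2\ge\cdots$ with the following property. Given everything else, the top $K$ curves on any compact interval form the Brownian system with floor $\cG_{K+1}$. We call it \emph{regular} if the curves have finite continuous means and the following hold.
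\begin{enumerate}
\item[(R1)] $\E(\cG_1(t)-\cG_K(t))=O(1+\sqrt{|t|})$ for each $K$.
\item[(R2)] Almost surely, as $K\to\infty$, we have $\cG_K(0)/\sqrt K\to-\infty$ and, for each $\tau$, $\max_{|t|\le\tau}|\cG_K(t)-\cG_K(0)|=O(\sqrt K)$.
\end{enumerate}

We shall use the following compactness principle. Take a sequence of systems, rescaled so that the terms $C_K$ vanish in the limit. Suppose that each $x_k(0)$ is tight and each $m_k$ is locally bounded. Then Lemma \ref{means} makes $m_k$ asymptotically equicontinuous, and (F2) makes the curves tight. By (F3) every limit has the Brownian resampling property. By (F2) the means converge, and the limit has sub-Gaussian increments.

\begin{prop}\label{tight}
Let $N,T\to\infty$, and put $X_k(t)=(x_k(s^2t)-m_1(0))/s$. Then $T/s^2\to\infty$ and the $X_k$ are tight. Every subsequential limit is a regular Brownian line ensemble on $[0,\infty)$ with a free end.
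\end{prop}

\begin{proof}
We keep the notation $m_k,w_K,h$ for the rescaled walks, so that $m_1(0)=0$ and $w_2(0)=1$. By Lemma \ref{MW} and \eqref{b}, we now have $e_K(\tau)=\sqrt{K\tau}+o(1)$ for fixed $K$. Pass to a subsequence along which $T/s^2$, each $w_K(0)$, and $h(t)$ for rational $t$ converge in $[0,\infty]$. Let $T_*=\lim T/s^2$. Lemma \ref{means}(iii) with $K=2$ shows that $T_*>0$, and that $h(t)$ is bounded for small $t>0$.

\emph{Each $w_K(0)$ is bounded.} Otherwise there is $K\ge2$ with $w_K(0)$ bounded and $w_{K+1}(0)\to\infty$. Lemma \ref{means}(iii), applied to $K+1$, shows that $T_*=\infty$ and that $h$ is locally bounded. So the top $K$ walks are tight, while $X_{K+1}\to-\infty$ locally uniformly in probability. On every $[0,\tau]$ the limit is a Brownian system with no floor. By Lemma \ref{gap}(i) below and (F4), its first gap at the free end has mean at least $c_K\sqrt\tau$. For large $\tau$ this contradicts $w_2(0)=1$.

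\emph{The limit exists for all times.} Let $t_*>0$ be the supremum of the $t<T_*$ for which $h(t)$ is bounded. On $[0,t_*)$ the compactness principle gives a limit $\cL$. For $t<t_*$, remove the floor of its top $K$ curves on $[0,t]$ and lower their endpoints to $\cL_K(t)$. By (F4), in the limit,
\begin{equation}\label{low}
 w_K(t)\ge c\sqrt{Kt}-h(t).
\end{equation}

Suppose that $t_*<\infty$. For small $\delta$, put $t_1=t_*-\delta$ and $t=t_*-\delta^2$. Put $t_2=t_*+\delta^2$ if $t_*<T_*$, and $t_2=T/s^2$ if $t_*=T_*$. In the first case $h(t_2)\to\infty$, and in the second $w_K(t_2)\to0$. In both cases Lemma \ref{means}(iii) gives $w_K(t_1)\le C'\sqrt K$ in the limit, with $C'$ independent of $K$ and $\delta$.

Now apply Lemma \ref{means}(i). The line $\ell$ stays bounded, because $m_K$ is bounded near $t$. In the first case $m_K(t_2)\to-\infty$ and $G(t_2)$ is uniformly integrable. In the second case $G(t_2)\to0$. Either way $\E D_2\to0$. Since $\theta\le2\delta$, we obtain in the limit
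\[
 w_K(t)\le\big(2C'\delta+C\sqrt\delta\big)\sqrt K .
\]
For $\delta$ small and then $K$ large, this contradicts \eqref{low}. Hence $t_*=T_*=\infty$.

\emph{The limit is regular.} Lemma \ref{means}(iii) gives (R1), and also
\begin{equation}\label{incr}
 |m_K(t)-m_K(0)|\le h(t)+C\sqrt{Kt}.
\end{equation}
With (F2) and the Borel--Cantelli lemma, this gives the second half of (R2).

Let $A_K=K^{-1}\sum_{k\le K}\cL_k$, with $K$ even. The function $\E A_K$ is concave, since without a floor the sum of the curves is a Brownian bridge. Fix $\tau>1$. Concavity on $[0,\tau^2]$ and \eqref{incr} give
\[
 \E A_K(\tau)-\E A_K(0)\ge-h(\tau^2)/\tau-C\sqrt K .
\]
By (F2), almost surely $A_K(0)\le A_K(\tau)+C\sqrt K$ for large $K$, with $C$ independent of $\tau$. As in \eqref{low}, almost surely $\cL_{K/2}(\tau)\le\cL_1(0)-c\sqrt{K\tau}$ for large $K$. Therefore
\[
 \cL_K(0)\le A_K(0)\le\tfrac12\big(\cL_1(\tau)+\cL_1(0)-c\sqrt{K\tau}\big)+C\sqrt K .
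\]
As $\tau$ is arbitrary, $\cL_K(0)/\sqrt K\to-\infty$.
\end{proof}

The GOE and GUE Airy points are rigid. After multiplication by a constant, each of these sequences $\zeta$ satisfies $\zeta_k+k^{2/3}\to0$ in probability \cite{Gu,OR}. The next lemma uses this to rule out random shifts and scales.

\begin{lem}\label{rigid}
Let $\xi_k=\alpha+\rho\zeta_k$, with $\zeta$ as above and with $\alpha$ and $\rho>0$ random. Suppose that for every $j$, given $\xi_1,\dots,\xi_j$, the sequence $(\xi_{j+k})_k$ is stochastically dominated by the unconditioned sequence $\xi$. Then $\alpha$ and $\rho$ are constants.
\end{lem}

\begin{proof}
For every $j\ge0$ we have $-\rho=\lim_k\xi_{j+k}/k^{2/3}$ in probability. So the conditional law of $-\rho$ given $\xi_1,\dots,\xi_j$ is dominated by its unconditional law. The conditional laws average to the unconditional one, so they equal it. Thus $\rho$ is both independent of $\xi$ and a function of $\xi$, and is constant. The same argument applies to $\alpha=\lim_k(\xi_{j+k}+\rho k^{2/3})$.
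\end{proof}

The domination hypothesis is preserved by weak limits, so Lemma \ref{inter} supplies it for every limit that we consider. We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cL$ be a limit from Proposition \ref{tight}. Put $\tau_j=2^j$, $a^j=\cL(\tau_j)$ and $\mathcal F_j=\sigma(\cL(t):t\ge\tau_j)$. By (R1) and the Borel--Cantelli lemma, almost surely $a^j_1-a^j_k=o(\tau_j)$ for each $k$. By backward martingale convergence, the law of $\cL(0)$ given $\mathcal F_j$ converges almost surely to its law given $\mathcal F_\infty=\bigcap_j\mathcal F_j$.

By Lemma \ref{floor} below, the law given $\mathcal F_j$ is the limit as $n\to\infty$ of the free-end laws of the floorless systems with endpoints $a^j_1,\dots,a^j_n$. So for almost every realization we can choose $n_j$ such that Proposition \ref{ident} below applies. It shows that, given $\mathcal F_\infty$, the sequence $\cL(0)$ has the law of $\alpha+\rho\chi$, where $\alpha$ and $\rho$ are $\mathcal F_\infty$-measurable.

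By Lemmas \ref{inter} and \ref{rigid}, $\alpha$ and $\rho$ are constants. They are determined by $\E\cL_1(0)=0$ and $\E(\cL_1(0)-\cL_2(0))=1$. Hence $(X_k(0))_k$ converges along the whole sequence, and by (F2) so do its moments. In particular $\sigma_{N,T}/s\to\rho\sigma_1$. The bounds on $\sigma_{N,T}$ follow from Lemma \ref{MW} and Proposition \ref{tight}.
\end{proof}

\section{Asymptotics of Brownian systems}\label{sec3}

This section proves the three results on Brownian motions that were used above. All systems here are Brownian and have no ceiling. Write $g_k=x_k-x_{k+1}$ for the gaps, and $\Sigma_k=x_1+\dots+x_k$.

\begin{lem}\label{gap}
Consider systems of $n$ curves, with or without a free end.
\begin{enumerate}
\item[(i)] Without a floor, the gap process is stochastically increasing in the gaps of the endpoints. Adding any floor makes the gap process stochastically smaller.
\item[(ii)] Without a floor, $\E\Sigma_k(t)$ is a convex function of the endpoints.
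\end{enumerate}
\end{lem}

\begin{proof}
Replace the curves by Gaussian walks on a grid, and the ordering constraint by the weight $\exp(-\sum_{k,t}e^{-\beta g_k(t)})$. Treat a floor in the same way. The original system is recovered by letting $\beta\to\infty$ and then refining the grid, and the means converge by (F2).

The new measure is the equilibrium of a Langevin dynamics with additive noise. Let $W(g)=\beta e^{-\beta g}$, and let $\Delta$ be the discrete Laplacian in $t$, with the Neumann condition at a free end. The drifts of $g_k$ and $\Sigma_k$ are
\[
 \Delta g_k+2W(g_k)-W(g_{k-1})-W(g_{k+1}),\qquad
 \Delta\Sigma_k+W(2\Sigma_k-\Sigma_{k-1}-\Sigma_{k+1}).
\]
Here the terms $W(g_0)$ and $W(g_n)$ are absent. In both sets of variables, each drift is nondecreasing in all the other variables. So solutions driven by the same noise obey the comparison principle.

A floor adds a nonpositive term to the drift of $g_{n-1}$. This proves (i). As $W$ is convex, a convex combination of two solutions $\Sigma$ is a supersolution for the combined endpoints. This proves (ii).
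\end{proof}

Write $F^n(b)$ for the floorless system whose endpoints are the first $n$ entries of the data $b$. By (F1) it increases with $n$.

\begin{lem}\label{floor}
Let $\cG$ be a regular Brownian line ensemble and $I$ a compact interval, possibly with a free end. Condition on $\cG$ outside $I$, and let $b$ be the resulting endpoints. Then almost surely $F^n(b)$ increases in law to $\cG|_I$.
\end{lem}

\begin{proof}
Constants may depend on $I$. By (F1), $F^n(b)$ is dominated by $\cG$. Subtract a constant so that all entries of $b$ are negative.

We first bound $F^n(b/2)$ uniformly in $n$. Let $U_k$ be the maximum of its $k$th curve, with $U_k=-\infty$ for $k>n$. Let $\beta_k$ be the largest endpoint of that curve. Let $Z_k$ be the maximum of a system of $k$ curves with endpoints and floor at $0$. Removing the ceiling of the curves $k,\dots,2k-1$ shows that $U_k$ is dominated by $\max\{\beta_k,U_{2k}\}+Z_k$, with $Z_k$ independent of $U_{2k}$. So $U_1$ is dominated by
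\[
 \sup_{j\ge0}\Big(\beta_{2^j}+\sum_{i\le j}Z_{2^i}\Big).
\]
By Lemma \ref{height} and (F2), $\sum_k\E(Z_k-C\sqrt k)_+<\infty$. By (R2), $\beta_k/\sqrt k\to-\infty$. Hence $\sup_n\E U_1<\infty$.

For $0<\eta<1/2$ we have $(1-\eta)b=(1-2\eta)b+2\eta(b/2)$. So (F1) and Lemma \ref{gap}(ii) give, uniformly in $n\ge k$ and $t\in I$,
\begin{equation}\label{cont}
 0\le\E\Sigma_k\big(F^n((1-\eta)b)\big)(t)-\E\Sigma_k\big(F^n(b)\big)(t)\le C(k,b)\,\eta .
\end{equation}

Finally, with probability tending to one, the bottom curve of $F^n((1-\eta)b)$ is nowhere more than $C\sqrt n$ below its lowest endpoint, by (F1) and (F4). Its endpoints have been raised by $\eta|b_n|\gg\sqrt n$. So by (R2) it lies above $\cG_n$ on all of $I$, with probability tending to one. On this event (F1) couples the remaining curves above those of $\cG$. Thus $\cG$ lies in law between $\lim_nF^n(b)$ and $\lim_nF^n((1-\eta)b)$. Let $\eta\to0$ and use \eqref{cont}.
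\end{proof}

The next lemma produces the parabola.

\begin{lem}\label{parab}
Let $\cG$ be a regular Brownian line ensemble on $\R$. Then $\E\cG_1(t)$ is a strictly concave quadratic polynomial in $t$.
\end{lem}

\begin{proof}
Fix $t_0<t_1$, put $L=t_1-t_0$, and define
\[
 \cG'(t_0+u)=\frac uL\,\cG\Big(t_0+\frac{L^2}u\Big),\qquad 0<u\le L .
\]
Time inversion maps Brownian bridges to Brownian bridges and preserves order. So $\cG'$ has the Brownian resampling property on $(t_0,t_1]$, and $\cG'(t_1)=\cG(t_1)$. By (R1), each gap of $\cG'(t_0+u)$ tends to $0$ in probability as $u\to0$.

By Lemma \ref{gap}(i), the gaps of the top $n$ curves of $\cG'$ on $[t_0+u,t_1]$ are dominated by those of the floorless system with the same endpoints. Those gaps depend on the endpoints only through their gaps, and continuously. Letting $u\to0$, we may replace the left endpoints by a single point. By Lemma \ref{gap}(i) again, we may then replace them by $\cG(t_0)$. Now let $n\to\infty$ and apply Lemma \ref{floor}. We conclude that on $(t_0,t_1]$ the gap process of $\cG'$ is dominated by the gap process $g$ of $\cG$.

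As $t_0\to-\infty$, the inversion becomes the reflection about $t_1$. Hence $(g(t_1+u))_{u\ge0}$ is dominated by $(g(t_1-u))_{u\ge0}$. Reversing time gives the opposite domination, so the two laws are equal, for every $t_1$. Composing two reflections shows that the law of $(g(t-u),g(t+u))$ does not depend on $t$.

For a floorless system on $[t-u,t+u]$, the mean height of the top curve above its chord is a function of the gaps of the endpoints. By Lemma \ref{floor} and monotone convergence,
\[
 2\E\cG_1(t)-\E\cG_1(t-u)-\E\cG_1(t+u)
\]
therefore does not depend on $t$. It is positive, because a floor strictly raises the mean of a bridge. A continuous function with these properties is a strictly concave quadratic.
\end{proof}

We need two results from the literature.

The first is the main theorem of \cite{AH}. Let $\mathcal A$ be the parabolic Airy line ensemble, normalized to have the standard Brownian resampling property. Then $\mathcal A(t)+2^{-1/2}t^2$ is stationary, and $\mathcal A(0)$ is a multiple of the GUE Airy points. Let $\cG$ be a Brownian line ensemble on $\R$. Suppose that for every $\eta>0$ there is $M$ with
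\begin{equation}\label{AH}
 \Prob\big(|\cG_1(t)+2^{-1/2}t^2|\le\eta t^2+M\big)\ge1-\eta\qquad\text{for all }t .
\end{equation}
Then $\cG$ has the law of $\mathcal A$ plus an independent random affine function. Other curvatures are reduced to this one by Brownian scaling.

The second is from \cite{W}. Let $p^n_\tau(y,y')=\det[p_\tau(y_i-y'_j)]$, where $p_\tau$ is the heat kernel. Write $y\prec x$ if $x_1\ge y_1\ge x_2\ge\dots\ge y_n\ge x_{n+1}$. Run $n$ independent Brownian motions $y_k$, killed when two of them meet. Run $n+1$ further independent Brownian motions $x_k$, each reflected off its neighbours $y_{k-1}$ and $y_k$. The transition density $q_\tau$ of the pair satisfies
\begin{equation}\label{War}
\begin{aligned}
 \int_{y\prec x}q_\tau\big((x,y),(x',y')\big)\,dy&=p^{n+1}_\tau(x,x'),\\
 \int_{x'\succ y'}q_\tau\big((x,y),(x',y')\big)\,dx'&=p^n_\tau(y,y').
\end{aligned}
\end{equation}

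\begin{prop}\label{ident}
Let $\tau_j,n_j\to\infty$, and let $a^j_1>\dots>a^j_{n_j+1}$ satisfy $a^j_1-a^j_k=o(\tau_j)$ for each $k$. Consider the systems $F^{n_j}(a^j)$ and $F^{n_j+1}(a^j)$ on $[0,\tau_j]$ with a free end. Suppose that the positions at the free end of both converge, in finite-dimensional distributions, to a sequence $\xi$ with $\xi_k/\sqrt k\to-\infty$ almost surely. Then $\xi$ has the law of $\alpha+\rho\chi$ for some constants $\alpha$ and $\rho>0$.
\end{prop}

\begin{proof}
We drop the index $j$ and pass to subsequences freely.

\emph{Step 1. Decimation.} By the Karlin--McGregor formula, the two laws at the free end have densities proportional to $\psi_n$ and $\psi_{n+1}$, where
\[
 \psi_r(x)=\det[\phi_i(x_l)]_{i,l\le r},\qquad \phi_i=p_\tau(\cdot-a_i).
\]
Let $z_1>\dots>z_{2n+1}$ be the union of independent samples of the two. Its density is proportional to
\begin{equation}\label{dec}
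 \sum_{|S|=n}\psi_n(z_S)\psi_{n+1}(z_{S^c})
 =2^n\,\psi_n(z_2,z_4,\dots)\,\psi_{n+1}(z_1,z_3,\dots).
\end{equation}
To prove the identity, take the square matrix with rows $(\phi_i(z_l))_l$ for $i\le n+1$ and $((-1)^l\phi_i(z_l))_l$ for $i\le n$. Laplace expansion along the last $n$ rows gives the left side, up to sign. Adding the $i$th row of the first group to the $i$th row of the second makes the matrix block triangular. This gives the right side, up to sign, and both sides are positive.

By hypothesis, $z$ converges to the ordered union of two independent copies $\xi,\xi'$.

\emph{Step 2. Doubling.} Start Warren's process at time $-\tau$ from $x=a$, with $y=a'$ distributed by Lebesgue measure on $\{a'\prec a\}$. Weight it by $\psi_n(y(0))$ and normalize. By \eqref{War} and \eqref{dec}, the pair $(x(0),y(0))$ has the law of the odd and even points of $z$.

Continue $y$ on $[0,\tau]$ as the floorless system ending at $a_1,\dots,a_n$, and call the result $\cE$. Given $a'$, it is the floorless system on $[-\tau,\tau]$ from $a'$ to $(a_1,\dots,a_n)$. We have
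\begin{equation}\label{rep}
 z_{2k}=\cE_k(0),\qquad z_{2k-1}=x_k(0),
\end{equation}
where $x_k$ is an independent Brownian motion, started from $a_k$ and reflected between $\cE_k$ and $\cE_{k-1}$.

Let $\cS$ be the floorless system on $[-\tau,\tau]$ with endpoints $a_1,\dots,a_n$ at both ends. Since $a_{k+1}\le a'_k\le a_k$, (F1) gives, for every $a'$, the stochastic dominations
\begin{equation}\label{sand}
 (\cS_{k+1})_k\le(\cE_k)_k\le(\cS_k)_k .
\end{equation}
Moreover $\cS_1(0)$ is dominated by $z_1$. Indeed, \eqref{War} implies
\[
 \int_{y\prec x}\psi_n(y)\,dy=\int_{b\succ(a_1,\dots,a_n)}p_\tau^{n+1}(x,b)\,db .
\]
So the odd points are the time $0$ positions of a floorless system from $a$ to a random $b$, with $b_k\ge a_k$ for $k\le n$.

\emph{Step 3. The limit of $\cS$.} By Step 2, each $\cS_k(0)$ is tight, and by (F2) its mean is bounded. In any limit $\cS_K(0)/\sqrt K\to-\infty$, by \eqref{sand} and $z_{2K}\le\max\{\xi_K,\xi'_K\}$.

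Apply Lemma \ref{means}(iii) to $\cS$. The hypothesis on $a$ gives $e_K(t)\to\sqrt{Kt}$. For fixed $t$ we can choose $K$ such that $w_K(0)>Ce_K(t)$ eventually. Hence $h(t)$ is bounded. The compactness principle gives a limit $\cS^\infty$, and it is regular by the argument at \eqref{incr}.

By Lemma \ref{parab} and symmetry, $\E\cS^\infty_1(t)=\E\cS_1^\infty(0)-\kappa t^2$ with $\kappa>0$. By (F2), condition \eqref{AH} holds after scaling. So $\cS^\infty$ is a scaled Airy line ensemble plus an independent affine function. The slope of this function is constant, since increments of $\cS_1^\infty$ have variance $O(|t|)$, and it is zero by symmetry. Its value at $0$ is constant by Lemmas \ref{inter} and \ref{rigid}. Thus, for constants $\alpha_0$ and $\rho_0>0$,
\begin{equation}\label{lim}
 \cS^\infty(t)\overset{d}{=}\alpha_0+\rho_0\,\mathcal A(t/\rho_0^2).
\end{equation}

\emph{Step 4. The limit of $\cE$.} Condition on any sequence of values of $a'$. By \eqref{sand} and the compactness principle, $\cE$ is tight, and its limits satisfy \eqref{AH} after the same scaling. So each limit is \eqref{lim} plus an affine function. Letting $|t|\to\infty$ in \eqref{sand} shows that the slope is zero. Letting $k\to\infty$ at $t=0$ shows, by rigidity, that the constant is zero. Hence $\cE$ converges to \eqref{lim}, also without the conditioning.

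\emph{Step 5. The odd points.} Let $B_k$ be the Brownian motion driving $x_k$. We show that $x_k(0)$ does not depend on the distant past.

Let $k\ge2$. Reflected paths driven by $B_k$ keep their order and coalesce when they meet. Suppose that
\[
 \cE_{k-1}(-t)+B_k(0)-B_k(-t)<\cE_k(0).
\]
Then the path started from the upper boundary at time $-t$ hits the lower boundary by time $0$. So all starting points at time $-t$ give the same $x_k(0)$. By \eqref{lim}, the limiting probability of this event tends to one as $t\to\infty$.

For $k=1$,
\[
 x_1(0)=B_1(0)+\max\Big\{a_1-B_1(-\tau),\ \max_{-\tau\le t\le0}\big(\cE_1(t)-B_1(t)\big)\Big\}.
\]
The mean of $\cS_1$ is concave and even. So by Step 3 it is eventually at most $C'-\kappa|t|/2$ for $1\le|t|\le\tau$. This includes the value $a_1$ at $|t|=\tau$. By \eqref{sand} and (F2), with probability close to one the maximum is attained at a bounded time, uniformly in $j$.

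Reflection is continuous in the boundaries. So \eqref{rep} shows that $z$ converges to a fixed functional of \eqref{lim} and of independent Brownian motions. By Brownian scaling,
\begin{equation}\label{univ}
 \xi\cup\xi'\overset{d}{=}\alpha_0+\rho_0Z,
\end{equation}
where the law of $Z$ does not depend on the sequences $a^j,\tau_j,n_j$.

\emph{Step 6. Identification.} Apply \eqref{univ} in the special case where $\tau=n^{1/3}$ and all $a_k$ are within $o(1)$ of $-\sqrt{2n\tau}$. By (F1) and (F4), the limit $\xi$ is then $2^{-1/2}\chi$. It satisfies the growth hypothesis, because the expected number of $\chi_k$ above $-u$ is $O(u^{3/2})$. Hence $Z$ is an affine image of the union of two independent copies of $\chi$.

The Laplace functional of a union of two independent copies is the square of that of one copy. So the law of $\xi\cup\xi'$ determines the law of $\xi$, and \eqref{univ} proves the proposition.
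\end{proof}

\end{document}
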